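\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Sp}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Lawson surfaces as Willmore minimizers]{Lawson Surfaces as Willmore Minimizers under a Single Rotational Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} \textit{Kusner conjectured that the Lawson surface $\xi_{g,1}$ minimizes the Willmore energy in genus $g$. For every $g\ge3$ we prove that a genus $g$ surface $\Sigma\subset\Sp^3$ which is invariant under one rotation of order $g+1$ about a circle satisfies
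\[
\W(\Sigma)\ge\Area(\xi_{g,1}),
\]
with equality only for conformal images of $\xi_{g,1}$. The result extends to arbitrary codimension. For every $g\ge2$ we also prove the inequality for all conformal immersions, symmetric or not, of a family of Riemann surfaces that includes the rectangular ones. The main tool is a monotonicity formula for the Willmore energy under a moving conformal normalization.}

\tableofcontents

\section{Introduction}

Let $f:\Sigma\to\Sp^n$, $n\ge3$, be a smooth immersion of a closed connected oriented surface, and let $H$ be the trace of its second fundamental form. The Willmore energy
\[
\W(f)=\int_\Sigma\Bigl(1+\tfrac14|H|^2\Bigr)\,d\mu_f
\]
is unchanged by M\"obius transformations of $\Sp^n$. Marques and Neves~\cite{MN14} proved that $\W\ge2\pi^2$ in $\Sp^3$ when the genus is positive, with equality only for conformal images of the Clifford torus. Bi and Zhou~\cite{BZ} made this rigidity quantitative, and Ni and Wang~\cite{NW} recently proved the inequality for tori in every codimension.

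This paper concerns the sharp bound in higher genus. Lawson~\cite{L70} constructed an embedded minimal surface $\xi_{g,1}\subset\Sp^3$ of each genus $g$. Kusner~\cite{K89} showed that
\[
A_g:=\Area(\xi_{g,1})<8\pi
\]
and conjectured that $\W\ge A_g$ for all surfaces of genus $g$; see \cite{KW26} for a recent discussion. Only embedded surfaces matter here, since a multiple point forces $\W\ge8\pi$ by the inequality of Li and Yau~\cite{LY82}.

Minimizers exist in every genus \cite{S93,BK03}, and two kinds of partial result identify them within smaller classes. First, Choe and Soret~\cite{CS09} proved that the first nonzero Laplace eigenvalue of $\xi_{g,1}$ is $2$. By Li--Yau~\cite{LY82} and Montiel--Ros~\cite{MR86}, it follows that $\xi_{g,1}$ minimizes $\W$ in its own conformal class. Second, Kusner, L\"u and Wang~\cite{KLW} proved the conjecture for surfaces in $\Sp^3$ invariant under certain subgroups of order $8(g+1)$ of the symmetry group of $\xi_{g,1}$.

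We keep only one symmetry. Write $\R^{n+1}=\C\times\R^{n-1}$, put $p=g+1$ and $\omega=e^{2\pi i/p}$, and let
\[
\rho(z,w)=(\omega z,w).
\]
We call $\{z=0\}\cap\Sp^n$ the \emph{axis}. The $\rho$-invariant surfaces of genus $g$ that we consider are conformal to the curves
\begin{equation}\label{curve}
\Sigma_a:\quad y^2=x^{2p}-2ax^p+1,\qquad a\in\C\setminus\{\pm1\},
\end{equation}
and $\xi_{g,1}$ corresponds to $a=0$. So the conformal type is free to vary in a noncompact moduli space of real dimension two, as it is for tori.

The difficulty is the one familiar from tori. As the conformal type degenerates, eigenvalue estimates for the area become too weak, and the mean curvature must be used. Marques and Neves use it through the parallel surfaces in their canonical family. But parallel surfaces can change topology, and the Clifford torus $\{|z|=|w|\}$ is itself $\rho$-invariant. It is therefore unclear how to obtain more than $2\pi^2$ in that way.

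We use the mean curvature by letting the conformal normalization vary along the surface. Suppose that a domain $\Omega_t\subset\Sigma$ grows by advancing at unit speed along flat cylinders. For each $t$, choose a M\"obius transformation $\Phi_t$ which puts the centre of mass of $\Phi_t\circ f$ on $\partial\Omega_t$ at the origin. We show in Theorem~\ref{mono} that
\[
t\longmapsto\text{the Willmore energy of $\Phi_t\circ f$ on $\Omega_t$}
\]
is nondecreasing. The cylinders can thus be discarded, and the pieces at their two ends can be normalized independently of each other. If these pieces are conformal copies of one half of $\xi_{g,1}$, an eigenvalue estimate gives $A_g/2$ for each.

This argument handles three open regions around $a=1,-1,\infty$. On the remaining compact set we compare $\W$ with the least energy of an equivariant map into a sphere, and we prove that this energy has no local minimum at or below the level $A_g$. Our main result follows.

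\begin{theorem}\label{main}
Let $g\ge3$ and $n\ge3$. Let $\Sigma\subset\Sp^n$ be a closed connected oriented embedded surface of genus $g$, not contained in the axis. Suppose that $\rho$ maps $\Sigma$ to itself and preserves its orientation. Then
\[
\W(\Sigma)\ge\Area(\xi_{g,1}).
\]
Equality holds if and only if $\Sigma$ is a M\"obius image of $\xi_{g,1}\subset\Sp^3\subset\Sp^n$.
\end{theorem}

For $n=3$, the conditions on the axis and the orientation are automatic. For the rectangular conformal types, which were singled out by Heller and Pedit~\cite{HP17}, no symmetry of the immersion is needed at all, and genus two is included.

\begin{theorem}\label{rect}
Let $g\ge2$, $n\ge3$ and $-1<a<1$. Every conformal immersion $f:\Sigma_a\to\Sp^n$ satisfies $\W(f)\ge\Area(\xi_{g,1})$, with equality only if $f$ parametrizes a M\"obius image of $\xi_{g,1}$.

In particular, this holds for every embedded surface of genus $g\ge2$ in $\Sp^3$ which is invariant under $\rho$ and under the reflection in a great sphere containing the axis.
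\end{theorem}

Theorem~\ref{grafted} proves this inequality for a larger family of Riemann surfaces, depending on $g+2$ real parameters. It also gives, on each of the two halves, a linear stability estimate in the spirit of~\cite{BZ}. We do not prove Kusner's conjecture for arbitrary surfaces, and in genus two we do not remove the reflection.

The combination of a centre of mass normalization with an eigenvalue bound is due to Hersch~\cite{H70} and Li--Yau~\cite{LY82}. Centres of mass of parallel circles, in one fixed normalization, are central to~\cite{NW}. Varying an equivariant spectral quantity over a moduli space is the method of~\cite{KKMS}. Holomorphic normal sections were used in the second variation of area by Micallef~\cite{M84}, and by Kusner and Wang~\cite{KW24} for minimal tori.

\medskip
\noindent\textbf{Outline of the paper.}
Section~2 identifies the conformal types and collects what we need about one half of $\xi_{g,1}$. Section~3 proves the monotonicity formula and Theorem~\ref{rect}, and treats the three ends of the moduli space. Section~4 treats the remaining compact part and completes the proof of Theorem~\ref{main}. A symmetrization result used there is proved in the Appendix.

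\section{Preliminaries on Cyclic Covers and Lawson Surfaces}

From now on $g\ge2$, so $p\ge3$. The compact Riemann surface \eqref{curve} has the automorphisms
\[
\rho(x,y)=(\omega x,y),\qquad \iota(x,y)=(x,-y),\qquad \sigma(x,y)=(x^{-1},x^{-p}y).
\]
They generate a group $G$ of order $4p$, in which $\iota$ is central and $\sigma\rho\sigma=\rho^{-1}$. The quotient $S=\Sigma_a/\langle\rho\rangle$ is a sphere with coordinate $\zeta=y+x^p$, and
\begin{equation}\label{cover}
x^p=\frac{\zeta^2-1}{2(\zeta-a)}.
\end{equation}
There are four fixed points of $\rho$. At the two \emph{positive} points $\zeta=\pm1$ it rotates by $2\pi/p$. At the two \emph{negative} points $\zeta=a,\infty$ it rotates by $-2\pi/p$. The group $\K=G/\langle\rho\rangle\cong\mathbb Z_2\times\mathbb Z_2$ consists of the identity and the three M\"obius transformations of $S$ which exchange these four marked points in pairs.

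\begin{lemma}[Conformal type]\label{type}
Let $\Sigma$ satisfy the hypotheses of Theorem~\ref{main}, with $g\ge2$. Then $\Sigma$ is $\rho$-equivariantly conformal to some $\Sigma_a$, where $a$ is determined up to sign. If $n=3$ and $\Sigma$ is also invariant under $(z,w)\mapsto(\bar z,w)$, then $-1<a<1$.
\end{lemma}

\begin{proof}
At a point of $\Sigma$ on the axis, the tangent plane is $\rho$-invariant. So it is either $\C\times\{0\}$ or fixed pointwise. In the second case the isometry $\rho|_\Sigma$ is the identity, which is excluded. Hence $\Sigma$ meets the axis transversally, say in $k$ points. At each of them $\rho$ rotates $\Sigma$ by $\pm2\pi/p$, according to the sign of the intersection. These signs add up to zero, so $k$ is even. (When $n=3$, transversality also shows that $\rho$ fixes a point outside $\Sigma$. It therefore preserves the two sides of $\Sigma$, and its orientation.)

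If the quotient has genus $h$, the Riemann--Hurwitz formula reads
\[
2p-4=p(2h-2)+k(p-1).
\]
For $p\ge3$ and $k$ even, the only solution is $h=0$, $k=4$. Choose a coordinate $\zeta$ on the quotient in which the positive points are $\pm1$ and the negative points are $a,\infty$. The other choices replace $a$ by $\pm a$. The covering has the same monodromy as \eqref{cover}, which proves the first claim.

The reflection induces an anticonformal involution of $S$. Its fixed set $\{\operatorname{Im}z^p=0\}$ is a circle through the four marked points, so $a$ is real. Traverse this circle with $\{\operatorname{Im}z^p>0\}$ on the left. Then the real function $z^p$ changes from negative to positive at each positive point, and from positive to negative at each negative point. The two kinds of point therefore alternate, that is, $|a|<1$.
\end{proof}

We next recall the properties of $\xi=\xi_{g,1}\subset\Sp^3\subset\C\times\C$ that we use. Write $w=w_1+iw_2$. The surface $\xi$ is embedded, minimal and of genus $g$. It contains the great circles which join the four points $(0,(\pm1\pm i)/\sqrt2)$ to the $2p$ points $(e^{i\pi(2j+1)/2p},0)$. It is invariant under the half-turns about these circles, under $\rho$, and under the three reflections
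\[
z\mapsto\bar z,\qquad w_1\mapsto-w_1,\qquad w_2\mapsto-w_2;
\]
see \cite{L70,KaW}. Moreover $A_g<8\pi$ by \cite{K89}, and $\lambda_1(\xi)=2$ by \cite[Corollary~3.3]{CS09}.

Each of these half-turns and reflections fixes a curve in $\xi$, so it acts anticonformally on $\xi$. The product $(z,w)\mapsto(e^{i\pi/p}\bar z,iw)$ of two of them permutes the marked points cyclically and exchanges their signs. Thus the marked points form a square, and $\xi\cong\Sigma_0$.

Set
\[
P=\xi\cap\{w_1\ge0\},\qquad P'=\xi\cap\{w_1\le0\}.
\]
The reflection $w_1\mapsto-w_1$ fixes a circle in the sphere $\xi/\langle\rho\rangle$, so $P/\langle\rho\rangle$ is a disc. It contains two marked points. They have opposite signs, because the conformal map $(z,w)\mapsto(\bar z,\bar w)$ exchanges them and conjugates $\rho$ to $\rho^{-1}$. Hence $P$ is connected and $\partial P$ consists of $p$ circles, of a common length $L$. Since $\chi(P)=2-p$, the surface $P$ is a planar domain.

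\begin{lemma}[Poincar\'e inequality on a half]\label{half}
Let $u\in W^{1,2}(P)$ satisfy $\int_{\partial P}u\,ds=0$. Then
\[
Q(u):=\int_P\bigl(|\nabla u|^2-2u^2\bigr)\,d\mu_\xi\ \ge\ 0.
\]
Moreover, there is a linear function $l$ on $\R^4$ with $\|u-l\|^2_{W^{1,2}(P)}\le C(g)\,Q(u)$. The inequality $Q(u)\ge0$ also holds when $P$ is replaced by a round hemisphere.
\end{lemma}

\begin{proof}
We have $\Delta w_1=-2w_1$ on $P$. On $\partial P$ we have $w_1=0$ and $\partial_\nu w_1=-1$, since $\xi$ meets the mirror orthogonally. Thus the bilinear form of $Q$ satisfies
\[
Q(w_1,\varphi)=-\int_{\partial P}\varphi\,ds\qquad\text{for all }\varphi\in W^{1,2}(P).
\]
It follows that $Q(u+cw_1)=Q(u)$ for every $c\in\R$. Choose $c$ so that $u+cw_1$ has mean zero on $P$, and extend this function evenly to $\xi$. Then $\lambda_1(\xi)=2$ gives $Q(u)\ge0$. The same argument applies to a hemisphere.

For the second assertion it suffices to show that the Neumann eigenspace of $P$ with eigenvalue $2$ is spanned by $\operatorname{Re}z$, $\operatorname{Im}z$ and $w_2$. We use Cheng's argument~\cite{C76}. If the eigenspace had dimension at least four, it would contain a nonzero function vanishing together with its gradient at an interior point. Near that point there would be at least four sectors of alternating sign. By Courant's theorem, the positive set and the negative set are both connected. In a planar domain this contradicts the Jordan curve theorem.
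\end{proof}

\begin{definition}
Let $\ell\ge0$. A \emph{grafted Lawson surface of height $\ell$} is a Riemann surface
\[
P\ \cup\ \bigl(\partial P\times[0,\ell]\bigr)\ \cup\ P'.
\]
The $p$ cylinders carry the product metric $ds^2+dt^2$. The half $P$ is attached at $t=0$ by the identity. The half $P'$ is attached at $t=\ell$ by an arbitrary translation in arc length on each circle.
\end{definition}

The gluing maps are real analytic, so this defines a Riemann surface of genus $g$, and $(s,t)$ extend to conformal coordinates across the seams.

\begin{lemma}\label{discs}
There is a bounded open set $\D\subset\C$ containing $\pm1$ with the following properties.
\begin{enumerate}
\item If $a\in\overline\D\setminus\{\pm1\}$, then $\Sigma_a$ is a grafted Lawson surface.
\item If $a\in\partial\D$, then $\Sigma_a$ is a grafted Lawson surface of height $0$, and the measure $ds$ on the seam is $G$-invariant.
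\item $(-1,1)\subset\overline\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M(\tau)$, $\tau=\ell+i\theta$, be the grafted surface of height $\ell$ with the same translation $\theta$ on all $p$ circles. The rotation $\rho$ acts on $M(\tau)$. The quotient is a sphere with two positive and two negative points, and it depends only on $q=e^{-2\pi\tau/L}$. As in Lemma~\ref{type}, $M(\tau)\cong\Sigma_a$ with $a^2=b(q)$ for a function $b$.

Enlarging the cylinders by a fixed conformal collar in $P$ extends the construction to $\ell>-\varepsilon$. A change of $\tau$ is realized by a real affine map of the enlarged cylinders. With the appropriate sign convention for $\theta$, its Beltrami coefficient is holomorphic in $\tau$. By \cite{AB60}, $b$ is therefore holomorphic in a neighbourhood of $\{0<|q|\le1\}$. As $q\to0$, an annulus of diverging modulus separates one positive and one negative point from the other two, so $b(q)\to1$. Thus $b$ extends holomorphically with $b(0)=1$. It is nonconstant, since $b(q)\ne1$ for $q\ne0$.

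Put $\D=\{a:a^2\in b(\{|q|<1\})\}$. This set is open and bounded, and it satisfies (1). Every point of $\partial\D$ corresponds to some $q$ with $|q|=1$, that is, to $\ell=0$.

Consider the conformal involutions $(\bar z,\bar w)$ and $(z,-w)$ of $\xi$. The first preserves each half, and acts on the circle $\partial P/\langle\rho\rangle$ by $s\mapsto s+L/2$. The second exchanges the halves, and acts on this circle by $s\mapsto c-s$. Both respect the identification of $s\in\partial P$ with $s+\theta\in\partial P'$. So they induce two distinct M\"obius involutions of $M(i\theta)/\langle\rho\rangle$, which exchange the marked points in pairs and preserve $ds$. They generate $\K$, and (2) follows.

For real $\tau$, the reflection $z\mapsto\bar z$ extends to $M(\tau)$ and fixes the four marked points, so $b$ is real. Since $b(1)=0$ and $b(0)=1$, the intermediate value theorem gives (3).
\end{proof}

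\section{Balanced Willmore Energy Is Monotone}

For $|v|<1$ let
\[
F_v(X)=(1-|v|^2)\frac{X-v}{|X-v|^2}-v,\qquad X\in\Sp^n.
\]
Given a nonzero finite measure $\nu$ on $\Sp^n$ without atoms, there is a unique $v$ with $\int F_v\,d\nu=0$; see \cite{H70,LY82,DE86}. We say that a map into $\Sp^n$ is \emph{balanced} on a curve if its integral with respect to the given measure $ds$ vanishes. We write $v^\top=v-\langle v,X\rangle X$, and we write $\W(f;\Omega)$ for the Willmore energy of $f$ on a domain $\Omega$.

Suppose that a closed Riemann surface is decomposed as
\[
\Sigma=\Omega\ \cup\ \bigl(\Gamma\times[0,\ell]\bigr)\ \cup\ \Omega',\qquad
\partial\Omega=\Gamma\times\{0\},\quad\partial\Omega'=\Gamma\times\{\ell\}.
\]
Here $\Gamma$ is a finite union of circles, and the product metric $ds^2+dt^2$ is conformal. Let $f:\Sigma\to\Sp^n$ be a conformal immersion. For each $t$, choose a M\"obius transformation $\Phi_t$ such that $\Phi_t\circ f$ is balanced on $\Gamma\times\{t\}$. Only the sum of the integrals over all the circles is required to vanish.

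The matrix $\int(I-X\otimes X)\,d\nu$ is positive definite for $\nu$ without atoms. So $\Phi_t$ can be chosen smoothly, by the implicit function theorem. Its generator $\dot\Phi_t\circ\Phi_t^{-1}$ is the sum of an infinitesimal rotation and a field $-v(t)^\top$. Composing $\Phi_t$ with a suitable path in $O(n+1)$, whose initial point is arbitrary, we remove the rotation. Thus
\[
\dot\Phi_t\circ\Phi_t^{-1}=-v(t)^\top.
\]

\begin{theorem}[Monotonicity formula]\label{mono}
Put $\tilde f(s,t)=\Phi_t(f(s,t))$. Let $H_t$ be the mean curvature of the immersion $\Phi_t\circ f$. Then
\begin{equation}\label{identity}
\W(f)=\W(\Phi_0\circ f;\Omega)+\W(\Phi_\ell\circ f;\Omega')
+\int_0^\ell\!\!\int_\Gamma\Bigl(|\partial_t\tilde f|^2+\tfrac14|H_t|^2|\partial_s\tilde f|^2\Bigr)\,ds\,dt.
\end{equation}
\end{theorem}

\begin{proof}
The Gauss equation gives
\[
\bigl(1+\tfrac14|H|^2\bigr)\,d\mu=\bigl(K+\tfrac12|\mathring{\II}|^2\bigr)\,d\mu,
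\]
where $K$ is the Gauss curvature. The term $|\mathring{\II}|^2d\mu$ is M\"obius invariant. If $\Phi$ multiplies the metric by $e^{2\varphi}$, then $K\,d\mu$ changes by $-\Delta(\varphi\circ f)\,d\mu$. Hence, for every smooth domain $U$,
\begin{equation}\label{change}
\W(\Phi\circ f;U)=\W(f;U)-\int_{\partial U}\partial_\nu(\varphi\circ f).
\end{equation}
The boundary term may be computed in any conformal metric. Along the flow of $-v^\top$, the derivative of $\varphi$ at the identity is $\langle v,X\rangle$.

Let $V=d\Phi_t(\partial_tf)$. Then $|V|=|\partial_s\tilde f|$ by conformality, and $\partial_t\tilde f=V-v^\top$, where $v^\top$ is evaluated at $\tilde f$. Set
\[
\mathcal E(t)=\W\bigl(\Phi_t\circ f;\ \Omega\cup(\Gamma\times[0,t])\bigr).
\]
Differentiate both the domain and the normalization, using \eqref{change} for the latter. This gives
\begin{equation}\label{derivative}
\mathcal E'(t)=\int_\Gamma\bigl(1+\tfrac14|H_t|^2\bigr)|V|^2\,ds-\int_\Gamma\langle v,V\rangle\,ds.
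\end{equation}
Differentiating $\int_\Gamma\tilde f\,ds=0$ gives $\int_\Gamma V\,ds=\int_\Gamma v^\top ds$. Since $V$ is tangent to the sphere, it follows that
\[
\int_\Gamma\langle v^\top,V\rangle\,ds=\int_\Gamma\langle v,V\rangle\,ds=\int_\Gamma|v^\top|^2\,ds.
\]
So \eqref{derivative} becomes
\[
\mathcal E'(t)=\int_\Gamma\Bigl(|V-v^\top|^2+\tfrac14|H_t|^2|V|^2\Bigr)\,ds.
\]
Finally, M\"obius invariance on the closed surface gives $\W(f)=\mathcal E(\ell)+\W(\Phi_\ell\circ f;\Omega')$. Integrating $\mathcal E'$ proves \eqref{identity}.
\end{proof}

The balancing condition in this formula is exactly the hypothesis of Lemma~\ref{half}. Combining the two gives the main result of this section.

\begin{theorem}\label{grafted}
Let $\Sigma$ be a grafted Lawson surface of genus $g\ge2$, and let $f:\Sigma\to\Sp^n$ be a conformal immersion.
\begin{enumerate}
\item $\W(f)\ge A_g$.
\item If $\W(f)\le A_g+\delta^2$, then some M\"obius image $f_1$ of $f$ satisfies
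\[
\|f_1-f_0\|_{W^{1,2}(P)}+\Bigl(\int_P|H_{f_1}|^2\,d\mu_{f_1}\Bigr)^{1/2}\le C(g)\,\delta,
\]
where $f_0$ is the inclusion of $\xi_{g,1}$. The same holds on $P'$, for a possibly different M\"obius image.
\item If $\W(f)=A_g$, then $f$ parametrizes a M\"obius image of $\xi_{g,1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{mono} with $\Omega=P$ and $\Omega'=P'$, and put $f_1=\Phi_0\circ f$. Since $f_1$ is conformal and $|f_1|=1$, its area on $P$ is $\frac12\int_P|\nabla f_1|^2=\frac12A_g+\frac12Q(f_1)$. Here $Q$ is summed over the components. Therefore
\begin{equation}\label{oneside}
\W(f_1;P)=\tfrac12A_g+\tfrac12Q(f_1)+\tfrac14\int_P|H_{f_1}|^2\,d\mu_{f_1}.
\end{equation}
Lemma~\ref{half} gives $Q(f_1)\ge0$. The same applies to $\Phi_\ell\circ f$ on $P'$, and (1) follows from \eqref{identity}.

For (2), the last two terms in \eqref{oneside} are each at most $\delta^2$. This settles the case $\delta\ge1$, so assume $\delta\le1$. By Lemma~\ref{half}, there is a linear map $B:\R^4\to\R^{n+1}$ with $\|f_1-Bf_0\|_{W^{1,2}(P)}\le C\delta$. As $|f_1|=1$, the quadratic form $B^TB-I$ has $L^1(P)$ norm at most $C\delta$.

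No nonzero quadratic form vanishes on $P$. Indeed, by analyticity such a form vanishes on $\xi$, and hence on the great circles listed in Section~2. Since $p\ge3$, it must then be a multiple of $w_1^2-w_2^2$, which does not vanish identically on $\xi$. Consequently $|B^TB-I|\le C\delta$, and $B$ is within $C\delta$ of a linear isometric embedding. Composing $\Phi_0$ with an orthogonal map proves (2).

For (3), we may assume by (2) that $\Phi_0=\mathrm{id}$ and $f=f_0$ on $P$. Suppose that $\ell>0$. By \eqref{identity}, $\partial_t\tilde f=0$ on the cylinders. That is,
\[
d\Phi_t(\partial_tf)=v(t)^\top\quad\text{at the point }f(s,0).
\]
Differentiate at $t=0$ and take the inner product with the unit normal $N$ of $\xi$ in $\Sp^3$. The derivative of the field $v^\top$ in the direction $\partial_tf$ lies in the span of $f$ and $\partial_tf$. We obtain
\begin{equation}\label{equality}
\langle\II(\partial_t,\partial_t),N\rangle=\langle v'(0),N\rangle\qquad\text{on }\partial P.
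\end{equation}
The left side is invariant under $\rho$ and under $w_2\mapsto-w_2$, and $N$ is equivariant under both. Averaging over the group they generate replaces $v'(0)$ by a vector in the span of the $w_1$-direction and $(\R^4)^\perp$. Such a vector is orthogonal to $N$ along $\partial P$. So the left side of \eqref{equality} is zero.

Mirror symmetry gives $\II(\partial_s,\partial_t)=0$ on $\partial P$, and minimality then gives $\II=0$ there. This is impossible, because the umbilics of $\xi$ are isolated. Hence $\ell=0$. Both halves are now measured in the same normalization, so $f$ is minimal on all of $\Sigma$. It is an embedding because $\W(f)<8\pi$, and its image contains $P$. By analyticity its image is $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rect}]
Combine Theorem~\ref{grafted} with Lemma~\ref{discs}(1),(3). The last assertion follows from Lemma~\ref{type}.
\end{proof}

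\begin{remark}
For $g=1$, the half $P$ is a flat cylinder whose height is half its circumference, and the proof of Theorem~\ref{grafted}(1) is unchanged. Every torus $\C/(\mathbb Z+\tau\mathbb Z)$ with $\operatorname{Im}\tau\ge1$ is a grafted Clifford torus. The remaining reduced moduli are those treated in \cite{LY82}. This gives another proof of the inequality $\W\ge2\pi^2$ for tori, due to \cite{MN14} in $\Sp^3$ and to \cite{NW} in $\Sp^n$.
\end{remark}

It remains to treat the end $a=\infty$. Write $a=\cosh\beta$ with $\operatorname{Re}\beta\ge0$, and put $r(a)=p^{-1}\operatorname{Re}\beta$. The function $x$ on $\Sigma_a$ is branched only over the circles $|x|=e^{\pm r(a)}$. Since $A_g<8\pi$, we can fix $T>0$ with $8\pi\tanh T>A_g$. Set
\[
\D_\infty=\{a:r(a)>2T\}.
\]
This is the exterior of an ellipse. For $a\in\overline{\D_\infty}$, write $x=e^{t+is}$ and $t_0=2T-r(a)\le0$, and put
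\[
\Omega=\{t\le t_0\},\qquad\Omega'=\{t\ge-t_0\}=\sigma(\Omega).
\]
These domains are separated by flat cylinders of height $2|t_0|$ and total circumference $4\pi$.

\begin{proposition}\label{infinity}
Let $g\ge3$ and $a\in\overline{\D_\infty}$. If $\Psi$ is a $\rho$-equivariant $W^{1,2}$ map from $\Omega$ to a sphere of any dimension, and $\Psi$ is balanced on $\partial\Omega$, then
\[
\frac12\int_\Omega|\nabla\Psi|^2\ge4\pi\tanh T>\frac{A_g}2.
\]
The same holds on $\Omega'$. Consequently, every $\rho$-equivariant conformal immersion $f:\Sigma_a\to\Sp^n$ has $\W(f)>A_g$.
\end{proposition}

\begin{proof}
Translate $t$ so that $\Omega=\{t\le0\}$ and the branch points in $\Omega$ lie at $t=-2T$. Let $m$ be the measure $\operatorname{sech}^2t\,ds\,dt$ on $\{-T\le t\le0\}$. Its mass is $4\pi\tanh T$. It suffices to prove
\begin{equation}\label{cap}
\int_\Omega|\nabla u|^2\ge2\int_\Omega|u|^2\,dm
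\end{equation}
for complex functions $u$ with zero boundary mean and $u\circ\rho=\omega^ju$, where $j\in\{-1,0,1\}$. Both sides split over the $\iota$-even and $\iota$-odd parts of $u$.

The even part descends to a disc in the $x$-plane. With the metric $\operatorname{sech}^2t\,(ds^2+dt^2)$ this disc is a round hemisphere, so Lemma~\ref{half} gives \eqref{cap}.

On $-2T<t<0$, the function $y$ is $x^{p/2}$ times a nowhere vanishing function of $x^p$. So the frequencies of the odd part in the variable $s$ lie in $p/2+j+p\mathbb Z$. Since $p\ge4$, they have absolute value at least $1$. It remains to note the inequality
\[
\int_{-2T}^0\bigl(|h'|^2+|h|^2\bigr)\,dt\ge2\int_{-T}^0|h|^2\operatorname{sech}^2t\,dt.
\]
It holds because the associated Neumann problem has a positive $C^1$ solution. This solution is $\operatorname{sech}t$ on $[-T,0]$ and $\cosh(t+2T)/\cosh^2T$ on $[-2T,-T]$.

For the last assertion, uniqueness of the balancing parameter $v$ gives $\rho v=v$. Thus $F_v\circ f$ is again $\rho$-equivariant, and we apply Theorem~\ref{mono}.
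\end{proof}

\section{From the Ends of the Moduli Space to Its Interior}

In this section $g\ge3$. Let $U$ be the sum of $2(n-1)$ copies of each of the three nontrivial real characters of $\K$. The group $G$ acts on $U$ through $\K$. Let it act on $\C$ by
\[
\rho z=\omega z,\qquad\iota z=z,\qquad\sigma z=\bar z.
\]
Write $\Sp$ for the unit sphere of $\C\oplus U$, and define
\[
E(a)=\inf\Bigl\{\frac12\int_{\Sigma_a}|\nabla\Psi|^2\ :\ \Psi\in W^{1,2}(\Sigma_a,\Sp)\text{ is $G$-equivariant}\Bigr\}.
\]
The constraints are preserved under weak convergence in $W^{1,2}$. So the infimum is attained whenever it is finite.

The quotient map of $\Sigma_a$ by $G$ is $\frac12(x^p+x^{-p})$, and its branch values are $\pm1,a,\infty$. A $G$-invariant conformal structure close to that of $\Sigma_a$ gives a covering of the sphere with the same monodromy, branched over $\pm1,a',\infty$ for some $a'$ close to $a$. It is therefore equivariantly isomorphic to $\Sigma_{a'}$. Conversely, every nearby $\Sigma_{a'}$ arises in this way. In particular, $E$ is continuous.

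Although the surfaces in Theorem~\ref{main} have only the symmetry $\rho$, they can be compared with $G$-equivariant maps. The following statement is proved in the Appendix.

\begin{proposition}[Symmetrization]\label{symm}
Let $\Sigma\cong\Sigma_a$ be as in Theorem~\ref{main}. Then $E(a)\le\W(\Sigma)$.
\end{proposition}

We bound $E$ from below by a minimum principle, starting with its boundary values.

\begin{lemma}\label{boundary}
We have $E\ge A_g$ on $\partial\D\cup\partial\D_\infty$.
\end{lemma}

\begin{proof}
The representation $\C\oplus U$ has no nonzero invariant vector. Hence an equivariant map has integral zero with respect to every $G$-invariant measure on the seam. For $a\in\partial\D$, Lemmas~\ref{discs}(2) and~\ref{half} give energy at least $A_g/2$ on each half. For $a\in\partial\D_\infty$, the domains $\Omega$ and $\Omega'$ meet along $\{|x|=1\}$, where $ds$ is $G$-invariant. So Proposition~\ref{infinity} applies to both.
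\end{proof}

\begin{proposition}\label{nomin}
The function $E$ has no local minimum with value less than $8\pi$.
\end{proposition}

\begin{proof}
Suppose that $a$ is such a local minimum, and let $\Psi$ attain $E(a)$. The distribution $\Delta\Psi+|\nabla\Psi|^2\Psi$ is equivariant and annihilates all equivariant test fields, so it vanishes. Thus $\Psi$ is weakly harmonic, and it is smooth by H\'elein's theorem~\cite{He90}.

The energy of $\Psi$ is also stationary under $G$-invariant variations of the conformal structure. Its stress-energy tensor is $G$-invariant, and hence zero. So $\Psi$ is a nonconstant branched minimal immersion. A branch point would force area at least $8\pi$, by the monotonicity formula for the cone over $\Psi$. Therefore $\Psi$ is an immersion.

Any nearby equivariant immersion is a conformal map on some $\Sigma_{a'}$, with $a'$ close to $a$. Its area is at least $E(a')\ge E(a)$. Consequently, the second variation of area satisfies
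\begin{equation}\label{stable}
I(Y)=\int\bigl(|\nabla^\perp Y|^2-|\langle\II,Y\rangle|^2-2|Y|^2\bigr)\,d\mu_\Psi\ge0
\end{equation}
for every equivariant normal field $Y$.

We now construct a field which violates \eqref{stable}. By the Codazzi equation, $\II^{2,0}$ is a holomorphic quadratic differential with values in the complexified normal bundle. It is equivariant. It is not identically zero, since $\Sigma_a$ is not a sphere.

At a fixed point of $\rho$, equivariance forces the tangent plane of $\Psi$ to be $\C\oplus\{0\}$. So $\rho$ acts trivially on the normal space there. If $\II^{2,0}$ vanishes to order $k$ at this point, invariance of its leading term gives $k+2\equiv0\pmod p$. In particular, $k\ge p-2$.

The holomorphic quadratic differential
\[
\phi=\frac{x^{p-2}\,dx^2}{y^2}
\]
is $G$-invariant. It vanishes to order $p-2$ at the four fixed points of $\rho$, and nowhere else. Hence $Y=\II^{2,0}/\phi$ is a nonzero equivariant holomorphic section of the complexified normal bundle.

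Regard $Y$ as a vector-valued function. Then $dY$ is the orthogonal sum of $\nabla^\perp Y$ and a part $(dY)^T$ tangent to the surface, and $|(dY)^T|=|\langle\II,Y\rangle|$. Stokes' theorem gives $\int|\partial Y|^2=\int|\bar\partial Y|^2$. Since $Y$ is holomorphic as a normal section, $\bar\partial Y$ is tangential. Therefore
\[
\int\bigl(|\nabla^\perp Y|^2+|(dY)^T|^2\bigr)=2\int|\bar\partial Y|^2\le2\int|(dY)^T|^2.
\]
It follows that
\[
I(\operatorname{Re}Y)+I(\operatorname{Im}Y)\le-2\int|Y|^2\,d\mu_\Psi<0,
\]
which contradicts \eqref{stable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{type}, $\Sigma\cong\Sigma_a$ for some $a\ne\pm1$. If $a\in\overline\D$, the inequality and its equality case follow from Lemma~\ref{discs}(1) and Theorem~\ref{grafted}. If $a\in\overline{\D_\infty}$, then $\W(\Sigma)>A_g$ by Proposition~\ref{infinity}.

Otherwise $a$ belongs to the open set
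\[
\mathcal R=\C\setminus\bigl(\overline\D\cup\overline{\D_\infty}\bigr).
\]
Its closure is a compact subset of $\C\setminus\{\pm1\}$. Suppose that $\W(\Sigma)\le A_g$. Then $E(a)\le A_g$ by Proposition~\ref{symm}, while $E\ge A_g$ on $\partial\mathcal R$ by Lemma~\ref{boundary}. So the minimum of $E$ on $\overline{\mathcal R}$ is attained at a point of $\mathcal R$, and it is at most $A_g<8\pi$. This contradicts Proposition~\ref{nomin}. Hence $\W(\Sigma)>A_g$ in this case too.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{symm}}

Let $f=(z,w):\Sigma_a\to\Sp^n$ be the $\rho$-equivariant conformal embedding of Lemma~\ref{type}. The function $z$ vanishes exactly at the four fixed points of $\rho$. The components of $w$ are functions on the sphere $S$.

Averaging over $\K$ preserves the energy and the unit norm, but leaves two problems. The $\K$-invariant part of $w$ must be converted into nontrivial characters. The four translates of $z$ must be replaced by one complex function. We treat these in turn.

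\subsection{The components along the axis}

Any two nonempty, connected, $\K$-invariant open subsets of $S$ intersect. To see this, suppose that two of them are disjoint, and choose a $\K$-invariant continuum in the first. The component of its complement which contains the second set is $\K$-invariant and conformally a disc. But a finite group of conformal automorphisms of a disc is cyclic, and $\K$ is not.

For a continuous $\K$-invariant function $\varphi$ on $S$, define
\[
\operatorname{med}\varphi=\inf\bigl\{c:\{\varphi<c\}\text{ has a $\K$-invariant component}\bigr\}.
\]
This quantity is monotone in $\varphi$ and commutes with adding constants. So it is continuous in the uniform norm. The preceding observation gives
\begin{equation}\label{median}
\inf_O\varphi\le\operatorname{med}\varphi\le\sup_O\varphi
\end{equation}
for every nonempty connected invariant open set $O$.

\begin{lemma}\label{signs}
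Let $\varphi$ be a smooth $G$-invariant function on $\Sigma_a$ with $\operatorname{med}\varphi=0$. For each nontrivial character $\chi$ of $\K$ there is a Lipschitz function $\varphi_\chi$ on $\Sigma_a$, transforming by $\chi$, such that
\[
\sum_\chi\varphi_\chi^2=\varphi^2,\qquad\sum_\chi|\nabla\varphi_\chi|^2=|\nabla\varphi|^2\quad\text{a.e.}
\]
\end{lemma}

\begin{proof}
No component of $\{\varphi\ne0\}\subset S$ is $\K$-invariant. Otherwise it would contain a relatively compact connected invariant open set, contrary to \eqref{median}.

In each $\K$-orbit of components choose a representative $O$. Its stabilizer has order at most two, so we can choose a nontrivial character $\chi$ which is trivial on the stabilizer. On $kO$, for $k\in\K$, set $\varphi_\chi=\chi(k)\varphi$ and set the other two functions equal to zero. On $\{\varphi=0\}$ set all three equal to zero. The resulting functions are Lipschitz, since $\varphi$ vanishes on the boundary of each component.
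\end{proof}

For $v$ in the open unit ball of $\{0\}\times\R^{n-1}$, the transformation $F_v$ commutes with $\rho$. Average each of the last $n-1$ components of $F_v\circ f$ over $\K$. Let $M(v)\in\R^{n-1}$ be the vector of medians of these averages. The map $M$ is continuous.

Let $O$ be the complement in $S$ of a $\K$-invariant union of four small closed discs around the marked points. Over $O$, the map $f$ stays a positive distance from the axis. Hence $F_v\circ f+v\to0$ uniformly over $O$ as $|v|\to1$. By \eqref{median}, $M$ extends continuously to the boundary sphere as $-\mathrm{id}$. So $M$ has a zero, and after replacing $f$ by $F_v\circ f$ we may assume that $M(0)=0$.

Decompose each component of $w$ into its four $\K$-isotypic parts. Keep the three nontrivial parts, and replace the invariant part by the three functions of Lemma~\ref{signs}. Orthogonality of characters shows that the resulting equivariant map $\hat w:\Sigma_a\to U$ satisfies
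\begin{equation}\label{what}
|\hat w|^2=\frac14\sum_{k\in\K}|w\circ k|^2,\qquad\int|\nabla\hat w|^2=\int|\nabla w|^2.
\end{equation}

\subsection{The rotating component}

Put
\[
Z=\tfrac12\bigl(z,\ z\circ\iota,\ \bar z\circ\sigma,\ \bar z\circ\sigma\iota\bigr):\Sigma_a\to\C^4.
\]
Then $Z\circ\rho=\omega Z$, and
\begin{equation}\label{Z}
|Z|^2=\frac14\sum_{k\in\K}|z|^2\circ k,\qquad\int|\nabla Z|^2=\int|\nabla z|^2.
\end{equation}

\begin{lemma}\label{phase}
If $p\ge4$, there is a $G$-equivariant Lipschitz function $\hat z:\Sigma_a\to\C$ with $|\hat z|=|Z|$ and $|\nabla\hat z|\le|\nabla Z|$ almost everywhere.
\end{lemma}

\begin{proof}
Let $S^\circ$ be $S$ with the marked points removed, and put $e=Z/|Z|$ over $S^\circ$. The length element $|de|$ descends to $S^\circ$ and is $\K$-invariant. Write $\Lambda(\gamma)=\int_\gamma|de|$. The closed form $\alpha=d\arg x$ also descends to $S^\circ$, and it satisfies $\iota^*\alpha=\alpha$ and $\sigma^*\alpha=-\alpha$.

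We claim that every piecewise smooth loop $\gamma$ in $S^\circ$ satisfies
\begin{equation}\label{loops}
\int_\gamma\alpha\le\Lambda(\gamma).
\end{equation}
After a small perturbation, $\gamma$ splits at its crossings into finitely many simple loops. So we may assume that it is simple. By \eqref{cover}, its period $\vartheta=\int_\gamma\alpha$ is then one of $0$, $\pm2\pi/p$, $\pm4\pi/p$. As $p\ge4$, we have $|\vartheta|\le\pi$. Along a lift of $\gamma$, the unit vector $e$ travels from some $e_0$ to $e^{i\vartheta}e_0$. The spherical distance between these points is $|\vartheta|$, which proves \eqref{loops}.

Fix a base point in $S^\circ$ and define
\[
\psi(\zeta)=\inf_\gamma\Bigl(\Lambda(\gamma)-\int_\gamma\alpha\Bigr),
\]
where $\gamma$ runs over paths from the base point to $\zeta$. By \eqref{loops}, $\psi$ is finite. It is locally Lipschitz, and almost everywhere
\begin{equation}\label{lip}
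|(d\psi+\alpha)(X)|\le|de(X)|\qquad\text{for all tangent vectors }X.
\end{equation}
This convex condition also holds for $\psi\circ\iota$, $-\psi\circ\sigma$ and $-\psi\circ\sigma\iota$. Replacing $\psi$ by the average of the four functions, we may assume that $\psi\circ\iota=\psi$ and $\psi\circ\sigma=-\psi$. Then
\[
\hat z=|Z|\,\frac{x}{|x|}\,e^{i\psi}
\]
is $G$-equivariant. By \eqref{lip},
\[
|\nabla\hat z|^2\le\bigl|\nabla|Z|\bigr|^2+|Z|^2|\nabla e|^2=|\nabla Z|^2.
\]
In particular, $\hat z$ extends by zero to a Lipschitz function on $\Sigma_a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{symm}]
By \eqref{what}, \eqref{Z} and Lemma~\ref{phase}, the equivariant map $\Psi=(\hat z,\hat w)$ takes values in $\Sp$. Its energy is at most that of $f$. Since $f$ is conformal,
\[
E(a)\le\frac12\int|\nabla\Psi|^2\le\frac12\int|\nabla f|^2=\Area(f)\le\W(\Sigma).\qedhere
\]
\end{proof}

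\end{document}
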